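\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Lip}{Lip}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Par}{\mathcal P}
\newcommand{\Gar}{\mathcal G}
\newcommand{\Pb}{\overline\Phi}

\title{Replica symmetry up to the de Almeida--Thouless line\\ in the negative spherical perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the densities $\alpha$ and margins $\kappa$ at which Gardner's replica-symmetric formula gives the volume of solutions of the spherical perceptron, including the nonconvex regime $\kappa<0$. The answer is a sign condition on an explicit function of one variable. For $\kappa\ge-1/2$, we prove that it is equivalent to the de Almeida--Thouless condition. The proof of this equivalence adapts the diffusion argument of Lopatto (2026) for the Sherrington--Kirkpatrick model.
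\end{abstract}

\section{Introduction}

The spherical perceptron is a basic random constraint satisfaction problem with continuous variables. Fix a density $\alpha>0$ and a margin $\kappa\in\R$. Let $G$ be an $M\times N$ matrix of independent standard Gaussians, with $M=\lfloor\alpha N\rfloor$ and rows $g_1,\dots,g_M$. Write $\nu_N$ for the uniform probability measure on the unit sphere $S^{N-1}$, and set
\[
Z_N=\nu_N\big\{x: g_a\cdot x\ge\kappa\text{ for all }a\le M\big\},
\qquad F_N=\frac1N\log Z_N .
\]
Let $\varphi$ be the standard Gaussian density, $\Pb$ its upper tail, and $H=\varphi/\Pb$. Throughout, $Z,Z',Z_0,Z_1,Z_2$ are independent standard Gaussians. The replica-symmetric prediction of Gardner \cite{Gardner} for the limit of $F_N$ is $F_{\mathrm{RS}}=\inf_{0\le r<1}\Gar(r)$, where
\begin{equation}\label{e:G}
\Gar(r)=\alpha\,\E\log\Pb\Big(\frac{\kappa-\sqrt r Z}{\sqrt{1-r}}\Big)+\frac{r}{2(1-r)}+\frac12\log(1-r).
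\end{equation}
The critical points of $\Gar$ are the solutions $q\in(0,1)$ of
\begin{equation}\label{e:fp}
\frac q{1-q}=\alpha\,\E\big[H(u)^2\big],\qquad u=\frac{\kappa-\sqrt qZ}{\sqrt{1-q}}.
\end{equation}
Put $\alpha_0(\kappa)=1/\E[(\kappa-Z)_+^2]$. If $\alpha<\alpha_0(\kappa)$, the infimum is attained at such a point, and otherwise it is $-\infty$; see the appendix.

We ask when this prediction is correct. For $\kappa\ge0$ the solution set is spherically convex, and the formula was proved by Shcherbina and Tirozzi \cite{ST}; see also \cite{Talagrand}. For $\kappa<0$ convexity is lost, and the model is a standard description of jamming \cite{FP}. Here the stability analysis of de Almeida and Thouless \cite{AT}, carried out for the perceptron in \cite{GD,FPSUZ}, leads to the parameter
\begin{equation}\label{e:A}
A=\alpha\,\E\big[H'(u)^2\big].
\end{equation}
The phase diagram predicted in \cite{FPSUZ} has two parts. For moderately negative $\kappa$, Gardner's formula should hold exactly when $A\le1$. For very negative $\kappa$, a discontinuous transition should occur while $A$ is still less than $1$.

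Much of the rigorous work on $\kappa<0$ concerns the existence of solutions. Stojnic \cite{Stojnic} showed that there are none for $\alpha>\alpha_0(\kappa)$. Montanari, Zhong and Zhou \cite{MZZ} found the asymptotics of the capacity as $\kappa\to-\infty$. El Alaoui and Sellke \cite{ES} gave an algorithm that finds solutions under a hypothesis on the predicted order parameter. More recently, a Parisi-type formula for the spherical perceptron with bounded potentials was announced in \cite{OpenAI}. We do not use that formula, and it does not by itself locate the replica-symmetric region. It is an infinite-dimensional minimization, and for concave potentials its energy term is concave in the order parameter (Proposition~\ref{p:tangent}), so a first-order condition need not identify the minimizer. To our knowledge, the boundary of the replica-symmetric region has not been determined for any negative margin.

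Our first theorem confirms the de Almeida--Thouless prediction on an explicit range of margins. We say that an event holds with high probability if its probability tends to $1$ as $N\to\infty$.

\begin{theorem}\label{t:main}
Fix $\alpha>0$ and $\kappa\ge-1/2$, and let $q$ solve \eqref{e:fp}. If $A\le1$, then $F_N\to\Gar(q)=F_{\mathrm{RS}}$ in probability. If $A>1$, there is $\varepsilon>0$ such that $F_N\le\Gar(q)-\varepsilon$ with high probability.
\end{theorem}

Taking $q$ to be a minimizer of $\Gar$, we see that for $\alpha<\alpha_0(\kappa)$ Gardner's formula holds if and only if $A\le1$. Our second theorem describes the replica-symmetric region at every margin. For $0\le\rho<1$, define
\begin{equation}\label{e:Delta}
\begin{gathered}
\Delta(\rho)=\alpha\,\E[J_\rho\log J_\rho]-\frac{\rho q}{2(1-q)}+\frac{\rho+\log(1-\rho)}2,\\
J_\rho=\frac1{\Pb(u)}\Pb\Big(\frac{u-\sqrt\rho Z'}{\sqrt{1-\rho}}\Big).
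\end{gathered}
\end{equation}

\begin{theorem}\label{t:criterion}
Fix $\alpha>0$ and $\kappa\in\R$, and let $q$ solve \eqref{e:fp}. If $\Delta\le0$ on $[0,1)$, then $F_N\to\Gar(q)=F_{\mathrm{RS}}$ in probability. Otherwise, there is $\varepsilon>0$ such that $F_N\le\Gar(q)-\varepsilon$ with high probability.
\end{theorem}

Both theorems are proved in Section~\ref{s:conclusion}. The passage from Theorem~\ref{t:criterion} to Theorem~\ref{t:main} uses the idea with which Lopatto \cite{Lopatto} established the de Almeida--Thouless line in the Sherrington--Kirkpatrick model. We explain it, and the other ingredients, at the end of the next section.

The following proposition, proved in the appendix, shows that a transition does occur at every negative margin.

\begin{proposition}\label{p:transition}
Fix $\kappa<0$. If $\alpha<\alpha_0(\kappa)$ is sufficiently close to $\alpha_0(\kappa)$, then $A>1$ at every minimizer of $\Gar$, and Gardner's formula fails.
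\end{proposition}

\section{Preliminaries}\label{s:prelim}

From now on we fix $\alpha$, $\kappa$ and a solution $q$ of \eqref{e:fp}, and write $V=1-q$. The variable $u$ is Gaussian with mean $\kappa/\sqrt V$ and variance $q/V$. We write $|\cdot|$ for the Euclidean norm. Scalar functions and inequalities are applied to vectors coordinatewise.

\subsection{The inverse Mills ratio}

A standard Gaussian conditioned to exceed $x$ has mean $H(x)$ and variance $1-H'(x)$. Sampford \cite{Sampford} proved that $0<H'<1$ and $H''>0$ on $\R$. Since $H'=H(H-x)$, we have $H''=H[(H-x)(2H-x)-1]$. Therefore
\begin{equation}\label{e:sampford}
H(x)-x>0,\qquad \big(H(x)-x\big)\big(2H(x)-x\big)>1 .
\end{equation}
Differentiating $H''=2HH'-H-xH'$ gives
\begin{equation}\label{e:LH}
\tfrac12H'''+\big(\tfrac x2-H\big)H''=-H'(1-H').
\end{equation}

\subsection{Parisi PDE}

Let $U:\R\to\R$ be Lipschitz, and let $\zeta$ be the distribution function of a finitely supported probability measure on $[0,1]$. Let $\Psi$ be the solution, given by the Cole--Hopf transform, of
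\[
\partial_t\Psi+\tfrac12\big(\Psi_{xx}+\zeta(t)\Psi_x^2\big)=0,\qquad \Psi(1,\cdot)=U,
\]
and set $\Par_U(\zeta)=\Psi(0,0)$. The next statement is the control representation of \cite{AC}. It follows from It\^o's formula and does not require $U$ to be convex.

\begin{proposition}\label{p:control}
Suppose that $U$ is smooth with bounded derivatives of all positive orders. Let $W$ be a Brownian motion. Then
\[
\Par_U(\zeta)=\sup_a\E\Big[U\Big(W_1+\int_0^1\zeta(t)a_t\,dt\Big)-\frac12\int_0^1\zeta(t)a_t^2\,dt\Big],
\]
where the supremum is over bounded progressively measurable processes. It is attained by $a_t=\Psi_x(t,Y_t)$, where $dY_t=\zeta(t)a_t\,dt+dW_t$ and $Y_0=0$. This process is a martingale with $a_1=U'(Y_1)$.
\end{proposition}

We also need the standard consequences of the Ghirlanda--Guerra identities and of Panchenko's ultrametricity theorem. Let $\mathfrak g=\sum_{p\ge1}2^{-p}\theta_p\mathfrak g_p$, where the $\mathfrak g_p$ are independent centered Gaussian processes on $S^{N-1}$ with covariances $(x\cdot x')^p$. Let $\mu_N$ be random finite measures on $S^{N-1}$, independent of $\mathfrak g$. Let $\langle\cdot\rangle$ denote averaging over independent samples $x^1,x^2,\dots$ from the probability measure proportional to $e^{N^{1/3}\mathfrak g}\mu_N$. Part (a) below is from \cite[Section 3.2]{Panchenko}, and part (b) combines \cite[Theorem 1.3 and Chapter 2]{Panchenko}.

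\begin{proposition}\label{p:GG}
\textup{(a)} Suppose that $\log\int e^{N^{1/3}\mathfrak g}\,d\mu_N$ has variance $O(N)$, uniformly in $\theta\in[0,3]^{\mathbb N}$. Then the error in each Ghirlanda--Guerra identity for the array $(x^l\cdot x^{l'})$ tends to zero on average over independent $\theta_p$ uniform on $[1,2]$.

\textup{(b)} Suppose that, along some sequence, the array converges in law under $\E\langle\cdot\rangle$ to an array satisfying these identities. Then the limit law of $x^1\cdot x^2$ is supported in $[0,1]$. If finitely supported laws $\zeta^k$ converge to it, $U$ is Lipschitz, and $g$ is an independent standard Gaussian vector, then
\[
\lim_N\E\log\big\langle e^{U(g\cdot x)}\big\rangle=\lim_k\Par_U(\zeta^k).
\]
\end{proposition}

\subsection{Approximate message passing}

Set $f(y)=V^{-1/2}H((\kappa-y)/\sqrt V)$ and $c_*=\alpha\E f'(\sqrt qZ)$. Starting from $\lambda^0=0$ and $x^1=\sqrt{q/N}\,(1,\dots,1)$, define
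\begin{equation}\label{e:AMP}
y^k=Gx^k-V\lambda^{k-1},\qquad \lambda^k=f(y^k),\qquad
x^{k+1}=V\big(N^{-1}G^{\mathsf T}\lambda^k-c_*x^k\big).
\end{equation}
For $0\le c\le q$, let $T(c)=\alpha V^2\,\E[f(Y)f(Y')]$, where $Y,Y'$ are centered jointly Gaussian with variances $q$ and covariance $c$. By \eqref{e:fp}, $T(q)=q$. Put $c_1=0$ and $c_{k+1}=T(c_k)$. Since $f$ is Lipschitz, the state evolution theorem and the conditioning lemma of \cite{Bolthausen,BM,BMN} give the following.

\begin{proposition}\label{p:AMP}
Fix $k\ge2$. In probability, $|x^k|^2\to q$, the empirical law of the entries of $y^k$ converges to $N(0,q)$ in the Wasserstein metric $W_2$, and
\[
N^{-1}V^2|\lambda^k-\lambda^{k-1}|^2\to2(q-c_k).
\]
Let $\mathcal F$ be generated by $(Gx^j,G^{\mathsf T}\lambda^j)_{j\le k}$. Let $\mathcal L$ be the span of $\lambda^1,\dots,\lambda^k$, and let $\mathcal X$ be an $\mathcal F$-measurable subspace containing $x^1,\dots,x^k$. Given $\mathcal F$, the matrix $P_{\mathcal L}^\perp GP_{\mathcal X}^\perp$ has the law of $P_{\mathcal L}^\perp\widetilde GP_{\mathcal X}^\perp$, where $\widetilde G$ is an independent copy of $G$ and $P^\perp$ denotes projection onto the orthogonal complement.
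\end{proposition}

\subsection{Proof overview}

We first write $\Delta$ in terms of a one-dimensional diffusion $X$, obtained from a Brownian motion conditioned to satisfy a single constraint. The function $a(s)=\alpha\E[H'(X_s)^2]$ starts at $A$, and $\Delta\le0$ as soon as $a\le1$. To bound $a$ we follow the scheme of \cite{Lopatto}. When $\alpha\E H'(u)\le1$, a supermartingale bound suffices. In the opposite case we prove that $q>1/2+\kappa^2/16$. This makes the initial density of $X$ monotone relative to its reversible measure, and a Doob transform together with a symmetric double integral gives $a\le A$. In \cite{Lopatto} the monotonicity comes from spin-flip symmetry. Here there is no such symmetry, and it comes from \eqref{e:sampford}.

In the Sherrington--Kirkpatrick model, convexity of the Parisi functional turns such a bound into a formula for the free energy. We replace that step by Theorem~\ref{t:criterion}, whose proof applies one upper bound twice. The bound is an interpolation inequality for concave potentials, in the spirit of Mourrat's bound for nonconvex models \cite{Mourrat}. It is one half of the expected Parisi formula, and we claim no novelty for it. Applied to the perceptron, it shows that $\Delta\le0$ is necessary.

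For sufficiency, we condition on the iteration \eqref{e:AMP}, as in \cite{Morita,DS}. In place of a second moment estimate we compare the remaining disorder with a planted model, as in \cite{CKPZ}. Fixing the overlap with the planted point, as in \cite{EK}, leaves another perceptron with concave potentials. The same upper bound then shows that the likelihood ratio is at most $\exp(N\sup\Delta+o(N))$. This produces the predicted volume of approximate solutions, which we round to exact ones.

\section{Explicit formulas for the replica-symmetric ansatz}

Given $u$, let $B$ be a Brownian motion on $[0,1]$, started at $0$ and conditioned on $B_1\ge u$. Define
\[
X_s=\frac{u-B_t}{\sqrt{1-t}},\qquad t=1-e^{-s},\qquad a(s)=\alpha\,\E\big[H'(X_s)^2\big].
\]
Thus $X_0=u$ and $a(0)=A$.

\begin{proposition}\label{p:diffusion}
The process $X$ solves
\begin{equation}\label{e:sde}
dX_s=\big(\tfrac12X_s-H(X_s)\big)\,ds+dW_s
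\end{equation}
for a Brownian motion $W$. Its transition density $T_s(x,y)$ is symmetric with respect to $\pi(x)=e^{x^2/2}\Pb(x)^2$, in the sense that $\pi(x)T_s(x,y)=\pi(y)T_s(y,x)$. Moreover,
\begin{equation}\label{e:Delta-a}
\Delta(\rho)=\frac12\int_0^\rho\frac{\rho-t}{(1-t)^2}\Big(a\big(-\log(1-t)\big)-1\Big)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
The process $B$ is the Doob transform of Brownian motion by $h(t,x)=\Pb((u-x)/\sqrt{1-t})$. Hence $dB_t=b_t\,dt+dW'_t$, where $W'$ is a Brownian motion and
\[
b_t=\partial_x\log h(t,B_t)=\frac{H(X_s)}{\sqrt{1-t}}.
\]
It\^o's formula and the time change give \eqref{e:sde}. Without the conditioning, $X_s$ given $X_0=x$ would be Gaussian with mean $e^{s/2}x$ and variance $e^s-1$. The conditioning multiplies this kernel by $\Pb(y)/\Pb(x)$. Therefore
\[
\pi(x)T_s(x,y)=\frac{\Pb(x)\Pb(y)}{\sqrt{2\pi(e^s-1)}}\exp\Big(-\frac{x^2+y^2-2e^{s/2}xy}{2(e^s-1)}\Big),
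\]
which is symmetric.

Since $h$ solves the backward heat equation,
\[
d\log h(t,B_t)=b_t\,dW'_t+\tfrac12b_t^2\,dt,\qquad db_t=-\frac{H'(X_s)}{1-t}\,dW'_t .
\]
The density of $B_\rho/\sqrt\rho$ relative to the standard Gaussian law is $J_\rho$, viewed as a function of $Z'$. Consequently,
\[
\alpha\,\E[J_\rho\log J_\rho]=\frac\alpha2\int_0^\rho\E[b_t^2]\,dt
=\frac{\alpha\rho}2\,\E[H(u)^2]+\frac12\int_0^\rho\frac{\rho-t}{(1-t)^2}\,a\big(-\log(1-t)\big)\,dt .
\]
We conclude using \eqref{e:fp} and $\int_0^\rho(\rho-t)(1-t)^{-2}dt=-\rho-\log(1-\rho)$.
\end{proof}

Since $a$ is continuous, \eqref{e:Delta-a} implies
\begin{equation}\label{e:local}
\Delta(\rho)=\tfrac14(A-1)\rho^2+o(\rho^2)\qquad\text{as }\rho\to0 .
\end{equation}

We record a second expression for $\Delta$. Given $u$, let $z=B_1-H(u)$. This variable is centered, has variance at most $1$, and has density
\begin{equation}\label{e:ell}
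\ell_u(z)=\frac{\mathbf 1\{z\ge u-H(u)\}}{\Pb(u)}\exp\big(-H(u)z-\tfrac12H(u)^2\big)
\end{equation}
relative to the standard Gaussian law. Let $k_u(\rho)$ be the relative entropy of $\sqrt\rho\,z+\sqrt{1-\rho}\,Z'$ with respect to that law. Centering a variable of mean $\mu$ lowers this relative entropy by $\mu^2/2$. Since $B_\rho/\sqrt\rho$ has the law of $\sqrt\rho B_1+\sqrt{1-\rho}\,Z'$, we obtain from \eqref{e:fp} that
\begin{equation}\label{e:k}
\Delta(\rho)=\alpha\,\E k_u(\rho)+\frac{\rho+\log(1-\rho)}2,
\qquad
\Gar(q)=\frac12\log V-\alpha\,\E k_u(1).
\end{equation}

\section{The sign of $\Delta$}

\subsection{Case I: $\alpha\E H'(u)\le1$}

\begin{proposition}\label{p:caseI}
If $\alpha\E H'(u)\le1$, then $a(s)\le1$ for all $s\ge0$.
\end{proposition}

\begin{proof}
By \eqref{e:LH} and \eqref{e:sde}, the bounded process $H'(X_s)$ is a supermartingale. As $0<H'<1$, it follows that $a(s)\le\alpha\E H'(X_s)\le\alpha\E H'(u)$.
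\end{proof}

\subsection{Case II: $\alpha\E H'(u)>1$}

\begin{proposition}\label{p:qlarge}
If $\kappa\ge-1/2$ and $\alpha\E H'(u)>1$, then $q>1/2+\kappa^2/16$.
\end{proposition}

\begin{proof}
Write $\bar u=\kappa/\sqrt V$ and $y=\E[H(u)^2]/\E H(u)$. Gaussian integration by parts and the identity $H'=H^2-xH$ give
\[
\E[uH(u)]=\bar u\,\E H(u)+\frac qV\,\E H'(u),\qquad
\E H'(u)=V(y-\bar u)\,\E H(u).
\]
Combining the second identity with \eqref{e:fp}, we find $\alpha\E H'(u)=q(1-\bar u/y)$. The hypothesis therefore says that $\kappa<0$ and
\[
y<y_1:=|\kappa|qV^{-3/2}.
\]
Apply Jensen's inequality to the convex function $H$, under the law of $u$ weighted by $H(u)$. This gives
\[
y\ge H\Big(\frac{\E[uH(u)]}{\E H(u)}\Big)=H\big(qy-|\kappa|\sqrt V\big).
\]
The map $y\mapsto y-H(qy-|\kappa|\sqrt V)$ is strictly increasing, so
\[
y_1>H(v_1),\qquad v_1=qy_1-|\kappa|\sqrt V=|\kappa|(2q-1)V^{-3/2}.
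\]
By \eqref{e:sampford}, $1<(y_1-v_1)(2y_1-v_1)=\kappa^2/V^2$. Thus $q>1-|\kappa|\ge1/2$. In particular $v_1>0$, so $y_1>H(0)=\sqrt{2/\pi}$ and
\[
q(1-q)^{-3/2}>2\sqrt{2/\pi}>1.59 .
\]
The left side is increasing in $q$, and at $q=33/64$ it equals $264/31^{3/2}<1.53$. Hence $q>33/64\ge1/2+\kappa^2/16$.
\end{proof}

\begin{proposition}\label{p:caseII}
If $q\ge1/2+\kappa^2/16$, then $a(s)\le A$ for all $s\ge0$.
\end{proposition}

\begin{proof}
Write the density of $u$ as $w\pi$. A direct computation gives
\[
q\,\frac{w'(x)}{w(x)}=2qH(x)-x+\kappa\sqrt V .
\]
By the arithmetic--geometric mean inequality and \eqref{e:sampford},
\[
2qH-x=(2q-1)(2H-x)+2V(H-x)\ge\sqrt{8(2q-1)V}\ge|\kappa|\sqrt V .
\]
So $w$ is nondecreasing. The function $\psi=(H')^2$ is bounded and increasing. By the symmetry in Proposition~\ref{p:diffusion},
\[
a(0)-a(s)=\frac\alpha2\iint\big(w(x)-w(y)\big)\big(\psi(x)-\psi(y)\big)\,\pi(x)T_s(x,y)\,dx\,dy\ge0 .
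\]
Each of the four terms in the product is integrable, because $w\pi$ is a probability density and $\psi$ is bounded.
\end{proof}

\section{The upper bound}

\subsection{Concave potentials}

\begin{proposition}\label{p:tangent}
Let $U$ be concave and as in Proposition~\ref{p:control}. Let $a^0$ be the optimal control for $\zeta_0$, and set $\Gamma_U(t)=\E[(a^0_t)^2]$. Then $\Gamma_U$ is nondecreasing, and for every $\zeta$,
\[
\Par_U(\zeta)\le\Par_U(\zeta_0)+\frac12\int_0^1\big(\zeta(t)-\zeta_0(t)\big)\Gamma_U(t)\,dt .
\]
\end{proposition}

\begin{proof}
Monotonicity holds because $a^0$ is a martingale. Let $Y_1=W_1+\int\zeta_0a^0$. For any control $a$, concavity gives
\[
U\Big(W_1+\int\zeta a\Big)\le U(Y_1)+a^0_1\int(\zeta a-\zeta_0a^0).
\]
After taking expectations, we may replace $a_1^0$ by $a_t^0$ inside the integral. Since $aa^0-a^2/2\le(a^0)^2/2$, we obtain
\[
\Par_U(\zeta)\le\E U(Y_1)+\frac12\int\zeta\Gamma_U-\int\zeta_0\Gamma_U .
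\]
The claim follows from $\Par_U(\zeta_0)=\E U(Y_1)-\frac12\int\zeta_0\Gamma_U$.
\end{proof}

Fix $0\le r_0\le r_1<1$ and $m\in(0,1)$, and let $\zeta_0$ be the distribution function of $m\delta_{r_0}+(1-m)\delta_{r_1}$. With $\E_i$ denoting expectation over $Z_i$,
\begin{equation}\label{e:1rsb}
\Par_U(\zeta_0)=\frac1m\E_0\log\E_1\Big[\Big(\E_2\,e^{U(\sqrt{r_0}Z_0+\sqrt{r_1-r_0}Z_1+\sqrt{1-r_1}Z_2)}\Big)^m\Big].
\end{equation}
Put $\chi=1-r_1+m(r_1-r_0)$ and
\[
\mathcal S(\zeta_0)=\frac{r_0}{2\chi}+\frac1{2m}\log\frac\chi{1-r_1}+\frac12\log(1-r_1).
\]

\begin{proposition}\label{p:upper}
Let $U$ be a random concave function such that $|U(0)|$ and $\Lip(U)$ have finite moments of all orders. Let $U_1,U_2,\dots$ be independent copies, independent of $G$, and suppose that $M/N\to\alpha$. For every $\varepsilon>0$, with high probability,
\[
\frac1N\log\int\exp\Big(\sum_{a\le M}U_a(g_a\cdot x)\Big)\,d\nu_N(x)\le\alpha\,\E\Par_U(\zeta_0)+\mathcal S(\zeta_0)+\varepsilon .
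\]
\end{proposition}

\begin{proof}
Adding one term $U(g\cdot x)$ to a Hamiltonian changes the logarithm of its partition function by $\log\langle e^{U(g\cdot x)}\rangle$. This quantity is at least $U(0)-\Lip(U)\langle|g\cdot x|\rangle$, and its exponential has mean at most $2e^{U(0)+\Lip(U)^2/2}$ over $g$. Its second moment is therefore bounded uniformly in the Hamiltonian. By the Efron--Stein inequality, it suffices to prove the bound in expectation. We may also replace $M$ by a Poisson variable of mean $\alpha N$. Finally, by mollification we may assume that $U$ is as in Proposition~\ref{p:control}.

Set $\Gamma=\alpha\E\Gamma_U$, $p_0=\Gamma(r_0)$ and $p_1=\Gamma(r_1)$. Let $Q_0$ be the quantile function of $\zeta_0$, and let $p=\Gamma\circ Q_0$. If $\zeta$ has quantile function $Q$, then
\[
\int_0^1(\zeta-\zeta_0)\Gamma\,dt=\int_0^1\int_{Q(w)}^{Q_0(w)}\Gamma(t)\,dt\,dw\le\int_0^1p\,(Q_0-Q)\,dw,
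\]
because $\Gamma$ is nondecreasing. Proposition~\ref{p:tangent} then gives
\begin{equation}\label{e:tangent}
\alpha\,\E\Par_U(\zeta)+\frac12\int_0^1pQ\le\alpha\,\E\Par_U(\zeta_0)+\frac12\int_0^1pQ_0 .
\end{equation}

Let $(v_j)$ be Poisson--Dirichlet weights with parameter $m$. Let $h_j=\sqrt{p_0}\,h+\sqrt{p_1-p_0}\,h^j$, where $h,h^1,h^2,\dots$ are independent standard Gaussian vectors in $\R^N$. With $M_t$ Poisson of mean $t\alpha N$, define
\[
\phi_N(t)=\frac1N\E\log\sum_jv_j\int\exp\Big(\sum_{a\le M_t}U_a(g_a\cdot x)+\sqrt{(1-t)N}\,h_j\cdot x+N^{1/3}\mathfrak g(x)\Big)\,d\nu_N(x).
\]
The expectation includes the parameters $\theta_p$. The last term in the exponent changes $\phi_N$ by $O(N^{-1/3})$, so it is enough to bound $\phi_N(1)$.

We use two standard facts \cite[Section 2.2]{Panchenko}. Suppose that the $v_j$ are multiplied by independent, identically distributed positive factors $w_j$ with $\E w_1^m<\infty$. Then the renormalized weights, after reordering, have the same law as before. Also, $\log\sum_jv_jw_j$ has mean $m^{-1}\log\E w_1^m$ and variance bounded in terms of $m$. Together with the first paragraph and the Gaussian Poincar\'e inequality, the second fact verifies the hypothesis of Proposition~\ref{p:GG}(a).

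Let $\langle\cdot\rangle$ be the Gibbs average on pairs $(x,j)$. Let $p_{12}$ equal $p_1$ if two samples have the same index $j$, and $p_0$ otherwise. Differentiating the Poisson law and integrating by parts, we obtain
\[
\phi_N'(t)=\alpha\,\E\log\big\langle e^{U(g\cdot x)}\big\rangle+\frac12\E\big\langle p_{12}\,x^1\cdot x^2\big\rangle-\frac{p_1}2 .
\]
Two samples have different indices with probability $m$, so $p_{12}$ has quantile function $p$. By the rearrangement inequality, for each $\theta$ the middle term is at most $\frac12\int pQ_N$, where $Q_N$ is the quantile function of $x^1\cdot x^2$. We claim that for every $t\in(0,1)$,
\begin{equation}\label{e:derivative}
\limsup_N\phi_N'(t)\le\alpha\,\E\Par_U(\zeta_0)+\frac12\int_0^1pQ_0-\frac{p_1}2 .
\end{equation}
The derivative is bounded uniformly in $N$, $t$ and $\theta$. So if the claim failed, Proposition~\ref{p:GG}(a) would provide a subsequence and values of $\theta$ along which it still fails, while the overlap array converges to one satisfying the Ghirlanda--Guerra identities. This contradicts Proposition~\ref{p:GG}(b) and \eqref{e:tangent}.

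It remains to bound $\phi_N(0)$. Let $b\ge1$ and $\xi\sim N(0,b^{-1}I_N)$. Spherical averages of $e^{y\cdot x}$ increase with the radius, so
\[
\Pp(|\xi|^2\ge N)\int e^{\sqrt N\,y\cdot x}\,d\nu_N(x)\le\E e^{y\cdot\xi}=e^{|y|^2/(2b)} .
\]
By Cram\'er's theorem, $\Pp(|\xi|^2\ge N)=\exp(-\frac N2(b-1-\log b)+o(N))$. Put $\delta=p_1-p_0$ and choose $b=\chi^{-1}+m\delta$. A Gaussian integral gives
\[
2\limsup_N\phi_N(0)\le b-1-\log b+\frac1m\log(b\chi)+p_0\chi .
\]
We also have $\int pQ_0-p_1=-p_0\chi-m\delta-(1-m)(1-r_1)\delta$. Therefore
\[
2\limsup_N\phi_N(0)+\int pQ_0-p_1\le\frac1\chi-1+\frac{\log\chi}m+\frac{1-m}m\log b-(1-m)(1-r_1)\delta .
\]
Inserting $\log b\le b(1-r_1)-1-\log(1-r_1)$ bounds the right side by $2\mathcal S(\zeta_0)$. Integrating \eqref{e:derivative} and using Fatou's lemma completes the proof.
\end{proof}

\subsection{Hard constraints}

\begin{proposition}\label{p:necessary}
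For all $r\in[0,1)$ and $\varepsilon>0$, we have $F_N\le\Gar(r)+\varepsilon$ with high probability. If $\Delta(\rho)>0$ for some $\rho$, there is $\varepsilon>0$ such that $F_N\le\Gar(q)-\varepsilon$ with high probability.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p:upper} with $U(t)=-K(\kappa-t)_+$, and let $K\to\infty$ in \eqref{e:1rsb} by monotone convergence. The choice $r_0=r_1=r$ gives the first claim. The choice $r_0=q$, $r_1=q+\rho V$ gives the bound
\[
\mathcal B(m)=\frac\alpha m\,\E\log\E_1\Big[\Pb\Big(\frac{u-\sqrt\rho Z_1}{\sqrt{1-\rho}}\Big)^m\Big]+\mathcal S(\zeta_0).
\]
We have $\mathcal B(1)=\Gar(q)$. At $m=1$, the derivative of the first term is $\alpha\E[J_\rho\log J_\rho]$, and that of the second is $-\rho q/(2V)+\frac12(\rho+\log(1-\rho))$. Hence $\mathcal B'(1)=\Delta(\rho)$. If this is positive, then $\mathcal B(m)<\Gar(q)$ for some $m<1$.
\end{proof}

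\section{The lower bound}

Throughout this section we assume that $\Delta\le0$ on $[0,1)$. By \eqref{e:local}, this implies $A\le1$.

\subsection{The planted model}

Let $n=N-O(1)$, and let $u_1,\dots,u_M$ be independent copies of $u$. We consider two laws for an $M\times n$ matrix $\widetilde G$ with rows $\tilde g_a$. Under $\Pp$, its entries are independent standard Gaussians, independent of $(u_a)$. Under $\Pp_*$, we sample $\xi^*$ from $\nu_n$ and, given $(u_a)$, independent variables $z_a$ with the densities $\ell_{u_a}$ in \eqref{e:ell}. We then set $\tilde g_a\cdot\xi^*=z_a$ and let the components of the rows orthogonal to $\xi^*$ be independent standard Gaussians. Given $(u_a)$, the likelihood ratio of $\widetilde G$ is
\[
L=\int\prod_{a\le M}\ell_{u_a}(\tilde g_a\cdot\xi)\,d\nu_n(\xi).
\]

\begin{proposition}\label{p:planted}
For every $\varepsilon>0$, we have $\Pp_*(L\le e^{\varepsilon N})\to1$.
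\end{proposition}

\begin{proof}
Write $\xi=\rho\xi^*+\sqrt{1-\rho^2}\,\xi'$, with $\xi'$ a unit vector orthogonal to $\xi^*$. The density of $\rho$ is at most $n(1-\rho^2)^{(n-3)/2}$. The variable $\log\sup\ell_u$ is integrable. Hence, for small $\delta>0$, the region $|\rho|>1-\delta$ contributes at most $1$ to $L$ with high probability.

For $K>0$, the concave function
\[
U_u^K(t)=-H(u)t-\tfrac12H(u)^2-\log\Pb(u)-K\big(u-H(u)-t\big)_+
\]
decreases to $\log\ell_u(t)$ as $K\to\infty$. Define
\[
Y_K(\rho)=\frac12\log(1-\rho^2)+\frac1N\log\int\exp\Big(\sum_aU^K_{u_a}\big(\rho z_a+\sqrt{1-\rho^2}\,\tilde g_a\cdot\xi'\big)\Big)\,d\nu_{n-1}(\xi').
\]
Fix $|\rho|\le1-\delta$ and put $\tau=|\rho|$. Proposition~\ref{p:upper} applies to this integral, with the pairs $(u_a,z_a)$ supplying the random potentials. Take $r_0=r_1=\tau/(1+\tau)$. With high probability, $Y_K(\rho)$ is at most $\varepsilon/4$ plus
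\begin{equation}\label{e:FP}
\frac{\tau+\log(1-\tau)}2+\alpha\,\E\log\E_2\exp U_u^K\big(\sqrt\tau\,\omega+\sqrt{1-\tau}\,Z_2\big),
\qquad\omega=\pm\sqrt\tau\,z+\sqrt{1-\tau}\,Z_0,
\end{equation}
where the sign is that of $\rho$.

As $K\to\infty$, the inner expectation decreases to a probability density relative to the standard Gaussian law, evaluated at $\omega$. Given $u$, the expected logarithm of any such density is at most the relative entropy of $\omega$. For either sign, that entropy is $k_u(\tau)$. By monotone convergence and \eqref{e:k}, the limit of \eqref{e:FP} is at most $\Delta(\tau)\le0$. So there is $K=K(\rho)$ such that $Y_K(\rho)\le\varepsilon/2$ with high probability.

With high probability, $\|\widetilde G\|$, $|(z_a)|$ and $|(H(u_a))|$ are all $O(\sqrt N)$. On this event, the Cauchy--Schwarz inequality shows that $Y_K$ is Lipschitz on $[-1+\delta,1-\delta]$, with a constant independent of $N$. Thus each $\rho$ has a deterministic neighborhood on which $Y_{K(\rho)}\le3\varepsilon/4$ with high probability. Finitely many of these neighborhoods cover the interval.
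\end{proof}

Set $D(u)=H(u)-u$, so that $D(u)+z\ge0$. The function $D$ is $1$-Lipschitz.

\begin{proposition}\label{p:null}
There is a constant $C$ with the following property. Fix $\varepsilon,\eta>0$ and $k\ge1$. Let $\mathcal L\subset\R^M$ be a random subspace of dimension at most $k$, such that $\widetilde G$ is independent of $((u_a),\mathcal L)$ under $\Pp$. Then, with high probability under $\Pp$,
\[
\nu_n\Big\{\xi:\big|\big(\eta-(D(u_a))_a-P_{\mathcal L}^\perp\widetilde G\xi\big)_+\big|\le C\eta^{3/2}\sqrt N\Big\}\ge e^{-N(\alpha\E k_u(1)+\varepsilon)} .
\]
\end{proposition}

\begin{proof}
Let $\gamma=\min(\varepsilon/3,\eta^3)$, and sample $(z_a)$ conditionally independently of $\mathcal L$. Let $\mathcal A$ be the set of $\mathbf z\in\R^M$ such that
\[
\sum_a\log\ell_{u_a}(z_a)\le N\big(\alpha\E k_u(1)+\gamma\big),\quad
\sum_a\big(\eta-D(u_a)-z_a\big)_+^2\le C_0\eta^3N,\quad
|P_{\mathcal L}\mathbf z|\le N^{1/4}.
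\]
Given $u$, the nonnegative variable $D(u)+z$ has Lebesgue density at most $1+H(u)$. For a suitable $C_0$, the first two conditions therefore hold with high $\Pp_*$-probability by the law of large numbers. The third also holds, since $\E_*|P_{\mathcal L}\mathbf z|^2\le k$.

Let $L_{\mathcal A}$ be the integral defining $L$, restricted to $\widetilde G\xi\in\mathcal A$. The ratio $L_{\mathcal A}/L$ is the posterior probability that $\widetilde G\xi^*\in\mathcal A$. Hence $L_{\mathcal A}\ge L/2$ with high $\Pp_*$-probability. Also $\Pp_*(L<e^{-\gamma N})\le e^{-\gamma N}$. By Proposition~\ref{p:planted}, the event
\[
\mathcal E=\big\{L_{\mathcal A}\ge\tfrac12e^{-\gamma N},\ L\le e^{\gamma N}\big\}
\]
has $\Pp_*$-probability tending to $1$.

Condition on $((u_a),\mathcal L)$. Outside a set of vanishing probability, $\Pp_*(\mathcal E)\ge1/2$, and so $\Pp(\mathcal E)\ge\frac12e^{-\gamma N}$. By Gaussian concentration, with high $\Pp$-probability $\widetilde G$ lies within Frobenius distance $2\sqrt{\gamma N}$ of some $G'\in\mathcal E$. The first condition defining $\mathcal A$ gives
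\[
\nu_n\{\xi:G'\xi\in\mathcal A\}\ge\tfrac12e^{-N(\alpha\E k_u(1)+2\gamma)} .
\]
For every $\xi$ in this set, $|P_{\mathcal L}^\perp\widetilde G\xi-G'\xi|\le2\sqrt{\gamma N}+N^{1/4}$. The second condition now gives the claim, with $C=\sqrt{C_0}+3$.
\end{proof}

\subsection{Approximate solutions}

For $\eta>0$, define
\[
S_\eta=\big\{x\in S^{N-1}:|(\kappa+\eta-Gx)_+|\le\eta^{4/3}\sqrt N\big\}.
\]

\begin{proposition}\label{p:approx}
For all sufficiently small $\eta>0$ and all $\varepsilon>0$, we have $\nu_N(S_\eta)\ge e^{N(\Gar(q)-\varepsilon)}$ with high probability.
\end{proposition}

\begin{proof}
Expanding $f$ in Hermite polynomials shows that $T$ is increasing and strictly convex on $[0,q]$. Since $T(q)=q$ and $T'(q)=A\le1$, we have $c<T(c)<q$ for $0\le c<q$. Hence $c_k\to q$. Fix $k\ge2$ with $2(q-c_k)\le\eta^3$.

In Proposition~\ref{p:AMP}, take $\mathcal X$ of dimension $k+1$ and containing $x^1,\dots,x^{k+1}$. By \eqref{e:AMP}, $G^{\mathsf T}\mathcal L\subset\mathcal X$. So for $\xi\in\mathcal X^\perp$ we have $G\xi=P_{\mathcal L}^\perp G\xi$. We may therefore write $G\xi=P_{\mathcal L}^\perp\widetilde G\xi$, where $\widetilde G$ is a Gaussian matrix on $\mathcal X^\perp\cong\R^{N-k-1}$, independent of $\mathcal F$.

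Let $\hat u=(\kappa-y^k)/\sqrt V$. The empirical law of its entries converges in $W_2$ to the law of $u$. Sample $(u_a)$ independently of everything else. After relabeling the rows by a permutation depending only on $\mathcal F$ and $(u_a)$, we have $|\hat u-(u_a)|=o(\sqrt N)$ in probability. The relabeling does not change the conditional law of $\widetilde G$. Moreover, $y^k+V\lambda^k-\kappa=\sqrt V D(\hat u)$.

Consider the points
\[
x=x'+\sqrt{1-|x'|^2}\,\xi,\qquad x'\in\mathcal X,\quad|x'-x^k|\le1/N,\quad\xi\in\mathcal X^\perp,\quad|\xi|=1 .
\]
We have $Gx^k=y^k+V\lambda^{k-1}$, and $\|G\|=O(\sqrt N)$ with high probability. Proposition~\ref{p:AMP} then shows that with high probability all these points satisfy
\[
\Big|Gx-\kappa-\sqrt V\big((D(u_a))_a+P_{\mathcal L}^\perp\widetilde G\xi\big)\Big|\le2\eta^{3/2}\sqrt N .
\]
Let $\xi$ range over the set in Proposition~\ref{p:null}, with $\eta/\sqrt V$ and $\varepsilon/2$ in place of $\eta$ and $\varepsilon$. Then $|(\kappa+\eta-Gx)_+|\le C'\eta^{3/2}\sqrt N$ for a constant $C'$. Thus $x\in S_\eta$ if $\eta$ is small.

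Under $\nu_N$, the variables $x'$ and $\xi$ are independent, $\xi$ is uniform, and $x'$ has density proportional to $(1-|x'|^2)^{(N-k-3)/2}$. The restriction on $x'$ therefore has probability $V^{N/2}e^{o(N)}$. We conclude by the second identity in \eqref{e:k}.
\end{proof}

\subsection{Rounding}

\begin{proposition}\label{p:round}
For every $\varepsilon\in(0,1)$ and all sufficiently small $\eta>0$, we have $Z_N\ge e^{-\varepsilon N}\nu_N(S_\eta)$ with high probability.
\end{proposition}

\begin{proof}
Put $\delta=\eta^{4/3}$ and $\sigma=\eta^{7/6}$. Let $\mathcal C$ be the set of unit vectors $\lambda\in\R^M$ with $\|\lambda\|_1\le2\eta^{1/3}\sqrt N$. For $g\in\R^M$, $\lambda\in\mathcal C$ and $t=\eta^{-1/6}$,
\[
g\cdot\lambda\le t\|\lambda\|_1+\Big(\sum_a(|g_a|-t)_+^2\Big)^{1/2}.
\]
So for small $\eta$, the Gaussian width of $\mathcal C$ is at most $\sqrt N/4$. Gordon's inequality \cite{Gordon} bounds $\E\min_{\mathcal C}|G^{\mathsf T}\lambda|$ below by $\sqrt{N-1}$ minus this width. By Gaussian concentration, with high probability $|G^{\mathsf T}\lambda|\ge\sqrt N/2$ on $\mathcal C$, and every row of $G$ has norm at most $2\sqrt N$. Fix such a matrix $G$.

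Let $x\in S_\eta$ and $b=\kappa+\eta/2-Gx$. For $\lambda\ge0$,
\[
\lambda\cdot b\le\delta\sqrt N|\lambda|-\tfrac12\eta\|\lambda\|_1 .
\]
If the right side is positive, then $\lambda/|\lambda|\in\mathcal C$. In all cases, therefore, $\lambda\cdot b\le2\delta|G^{\mathsf T}\lambda|$. By the minimax theorem, there is $v$ with $|v|\le2\delta$ and $Gv\ge b$. That is, $G(x+v)\ge\kappa+\eta/2$.

Let $w\sim N(0,\sigma^2I_N/N)$, and consider the symmetric set
\[
\mathcal K=\{w:\|Gw\|_\infty\le\eta/4,\ |w|\le2\sigma\}.
\]
\v Sid\'ak's inequality \cite{Sidak} states that a centered Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Hence
\[
\Pp(w\in\mathcal K)\ge\Pp\big(|Z|\le\eta/(8\sigma)\big)^M-e^{-N/2}\ge e^{-\varepsilon N/3}
\]
for small $\eta$ and large $N$. By the symmetry of $\mathcal K$ and Jensen's inequality,
\[
\Pp(w\in v+\mathcal K)\ge e^{-N|v|^2/(2\sigma^2)}\,\Pp(w\in\mathcal K)\ge e^{-\varepsilon N}
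\]
for small $\eta$. On this event, $G(x+w)\ge\kappa+\eta/4$ and $\big||x+w|-1\big|\le2\delta+2\sigma$. Since $|\kappa|(2\delta+2\sigma)\le\eta/4$ for small $\eta$, the point $(x+w)/|x+w|$ satisfies every constraint. If $x$ has law $\nu_N$ and is independent of $w$, this point also has law $\nu_N$. Integrating over $x\in S_\eta$ proves the claim.
\end{proof}

\section{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
If $\Delta$ takes a positive value, the conclusion is the second part of Proposition~\ref{p:necessary}. Suppose that $\Delta\le0$. By Propositions~\ref{p:approx} and~\ref{p:round}, for every $\varepsilon>0$ we have $F_N\ge\Gar(q)-2\varepsilon$ with high probability. The first part of Proposition~\ref{p:necessary} gives $F_N\le\Gar(r)+\varepsilon$ with high probability, for every $r$. Hence $q$ minimizes $\Gar$, and $F_N\to\Gar(q)$ in probability.
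\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $A>1$, then $\Delta$ is positive at small $\rho>0$ by \eqref{e:local}. Suppose that $A\le1$. If $\alpha\E H'(u)\le1$, Proposition~\ref{p:caseI} gives $a\le1$. Otherwise, Propositions~\ref{p:qlarge} and~\ref{p:caseII} give $a\le A\le1$. In both cases $\Delta\le0$ by \eqref{e:Delta-a}. The result now follows from Theorem~\ref{t:criterion}.
\end{proof}

\begin{remark}
The restriction $\kappa\ge-1/2$ enters only through Proposition~\ref{p:qlarge}. At any margin, Gardner's formula holds if $\alpha\E H'(u)\le1$, or if $A\le1$ and $q\ge1/2+\kappa^2/16$. The computations in \cite{FPSUZ} suggest that $A\le1$ remains the exact condition down to $\kappa\approx-2$. We have not proved this. By Theorem~\ref{t:criterion}, it is now a question about the explicit function \eqref{e:Delta}.
\end{remark}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{p:transition}]
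We first describe $\Gar$ for arbitrary $\kappa$. Gaussian integration by parts gives
\[
2(1-r)\Gar'(r)=\frac r{1-r}-\alpha\,\E\Big[H\Big(\frac{\kappa-\sqrt rZ}{\sqrt{1-r}}\Big)^2\Big].
\]
So $\Gar'(0)<0$, and the critical points are the solutions of \eqref{e:fp}. By dominated convergence, $2(1-r)\Gar(r)\to1-\alpha/\alpha_0(\kappa)$ as $r\to1$. For $\alpha<\alpha_0(\kappa)$, the minimum is therefore attained in $(0,1)$. Next, $\Pb(x)\le e^{-x_+^2/2}$ and $\E[(\kappa-\sqrt rZ)_+^2]=1/\alpha_0(\kappa)+O(1-r)$. For $\alpha\ge\alpha_0(\kappa)$, these give $\Gar(r)\le\frac12\log(1-r)+O(1)$ as $r\to1$, and so $F_{\mathrm{RS}}=-\infty$.

Now fix $\kappa<0$ and let $\alpha$ increase to $\alpha_0(\kappa)$. Since $\Gar(r)$ is continuous in $\alpha$ for each $r$, we have $\min\Gar\to-\infty$. On compact subsets of $[0,1)$, $\Gar$ stays bounded below. Hence the minimizers $q$ tend to $1$. By \eqref{e:fp}, the bounds $0\le H(x)-x_+\le1$, and dominated convergence,
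\[
A=\frac{q\,\E[H'(u)^2]}{(1-q)\,\E[H(u)^2]}\longrightarrow\frac{\Pp(Z<\kappa)}{\E[(\kappa-Z)_+^2]} .
\]
Integration by parts gives $\E[(\kappa-Z)_+^2]=\Pp(Z<\kappa)+\kappa\,\E[(\kappa-Z)_+]$, so the limit exceeds $1$. The failure of Gardner's formula follows from \eqref{e:local} and Theorem~\ref{t:criterion}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AT} J. R. L. de Almeida and D. J. Thouless. Stability of the Sherrington--Kirkpatrick solution of a spin glass model. \emph{J. Phys. A} 11 (1978).

\bibitem{AC} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{BM} M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory} 57 (2011).

\bibitem{BMN} R. Berthier, A. Montanari, and P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. \emph{Inf. Inference} 9 (2020).

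\bibitem{Bolthausen} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{Morita} E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}. Springer, 2019.

\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins, and L. Zdeborov\'a. Information-theoretic thresholds from the cavity method. \emph{Adv. Math.} 333 (2018).

\bibitem{DS} J. Ding and N. Sun. Capacity lower bound for the Ising perceptron. \emph{Proc. STOC} (2019).

\bibitem{EK} A. El Alaoui and F. Krzakala. Estimation in the spiked Wigner model: a short proof of the replica formula. \emph{Proc. ISIT} (2018).

\bibitem{ES} A. El Alaoui and M. Sellke. Algorithmic pure states for the negative spherical perceptron. \emph{J. Stat. Phys.} 189 (2022).

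\bibitem{FP} S. Franz and G. Parisi. The simplest model of jamming. \emph{J. Phys. A} 49 (2016).

\bibitem{FPSUZ} S. Franz, G. Parisi, M. Sevelev, P. Urbani, and F. Zamponi. Universality of the SAT-UNSAT (jamming) threshold in non-convex continuous constraint satisfaction problems. \emph{SciPost Phys.} 2 (2017).

\bibitem{Gardner} E. Gardner. The space of interactions in neural network models. \emph{J. Phys. A} 21 (1988).

\bibitem{GD} E. Gardner and B. Derrida. Optimal storage properties of neural network models. \emph{J. Phys. A} 21 (1988).

\bibitem{Gordon} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317. Springer, 1988.

\bibitem{Lopatto} P. Lopatto. Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model. arXiv:2604.11921 (2026).

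\bibitem{MZZ} A. Montanari, Y. Zhong, and K. Zhou. Tractability from overparametrization: the example of the negative perceptron. \emph{Probab. Theory Related Fields} 188 (2024).

\bibitem{Mourrat} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{OpenAI} OpenAI. The free energy of the spherical random perceptron. Preprint (2026).

\bibitem{Panchenko} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{Sampford} M. R. Sampford. Some inequalities on Mill's ratio and related functions. \emph{Ann. Math. Statist.} 24 (1953).

\bibitem{ST} M. Shcherbina and B. Tirozzi. Rigorous solution of the Gardner problem. \emph{Comm. Math. Phys.} 234 (2003).

\bibitem{Sidak} Z. \v Sid\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62 (1967).

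\bibitem{Stojnic} M. Stojnic. Negative spherical perceptron. arXiv:1306.3980 (2013).

\bibitem{Talagrand} M. Talagrand. \emph{Mean Field Models for Spin Glasses}, Volumes I and II. Springer, 2011.

\end{thebibliography}

\end{document}
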